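# Completing $\frac14$-Dense Partial Latin Squares of Large Order

Claude

*Autonomous unpublished manuscript*

## Abstract

A partial Latin square of order $n$ is **$\epsilon$-dense** if each row, column and symbol is used at most $\epsilon n$ times. Daykin and Häggkvist conjectured that every $\frac14$-dense partial Latin square can be completed. We prove this for all sufficiently large $n$. The constant $\frac14$ is best possible, and the largest constant previously known was $0.231$.

In Section 4 we solve the fractional version of the problem for every $n$, by a short duality argument. In Sections 5–7 we determine when that argument is nearly tight, and use absorption to obtain a completion with no loss in density.

## 1. Summary of Results

Bartlett [4] proved that an $\epsilon$-dense partial Latin square with at most $\delta n^2$ filled cells is completable if $\epsilon<\frac1{12}$ and $\delta<(1-12\epsilon)^2/10409$. For large orders, we remove the condition on $\delta$ and raise $\epsilon$ to its optimal value.

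**Theorem 1.1.** *There is an $n_0$ such that every $\frac14$-dense partial Latin square of order $n\ge n_0$ is completable.*

We do not compute $n_0$, and the conjecture remains open for smaller orders. The proof starts from the following result, whose terms are defined in Section 2.

**Theorem 1.2.** *Let $G$ be a divisible tripartite graph and $\mathcal T$ a family of its triangles. If every edge $uv$ lies in at least $\frac23\max\{d(u),d(v)\}$ members of $\mathcal T$, then $G$ has a fractional decomposition using $\mathcal T$. In particular, $G$ has a fractional decomposition if its parts have size $n$ and $d(v)\ge 3n/4$ for all $v$.*

This also gives the optimal constant in the triangulation theorem of [4].

**Corollary 1.3.** *Fix $\epsilon<\frac14$. For large $n$, every divisible tripartite graph with parts of size $n$ and $d(v)\ge(1-\epsilon)n$ for all $v$ has a triangle decomposition.*

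## 2. Basic Definitions

We identify the rows, columns and symbols of a partial Latin square $P$ with the parts $A,B,C$ of $K_{n,n,n}$. The filled cells, or **entries**, are then edge-disjoint triangles. Let $G_P$ be the graph left when their edges are deleted. Completing $P$ is the same as decomposing $G_P$ into triangles. A **non-edge** is a nonadjacent pair of vertices from different parts.

Direct all edges cyclically, $A\to B\to C\to A$. A **chain** is a real function on the edges. We identify a subgraph with its indicator function, and a walk with the signed sum of its edges, where an edge traversed backwards counts $-1$. Let $\partial$ be the linear map with $\partial(u\to v)=v-u$. A **circulation** is a chain $Z$ with $\partial Z=0$.

A graph is **divisible** if it is a circulation, and then $d(v)$ denotes the common in- and out-degree of $v$. If $P$ is $\frac14$-dense, then $G_P$ is divisible and has $d(v)\ge3n/4$. A **fractional decomposition** of $G$ using $\mathcal T$ expresses $G$ as a nonnegative combination of triangles of $\mathcal T$.

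## 3. $\epsilon$-Dense Partial Latin Squares

The following conjecture appears in [8]. Wanless [19] showed that its constant cannot be increased.

**Conjecture 3.1.** *Every $\frac14$-dense partial Latin square is completable.*

The first results for constant $\epsilon$, by Chetwynd and Häggkvist [7], Gustavsson [14] and Bartlett [4], used trades and reached about $10^{-4}$. Barber, Kühn, Lo, Osthus and Taylor [3] then reduced the asymptotic problem to a fractional one. For large $n$ this led to every $\epsilon<\frac1{25}$ (Bowditch and Dukes [6]), $\epsilon=\frac2{25}$ (Yu and Feng [20]), every $\epsilon<\frac15$ (He and Cheng [16]), and $\epsilon=0.231$ (Allsop, Bowtell, Lesgourgues and Petrova [1]). The nonpartite analogue, Nash-Williams' conjecture, was proved by Delcourt and Postle [11].

Our proof has four steps.

1. We prove Theorem 1.2 by applying Farkas' lemma and normalizing the dual solution with a convex program.
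2. We show that this argument has room to spare unless $P$ nearly splits into two diagonal blocks.
3. If $P$ does nearly split, we remove triangles from $G_P$ until the counting constraints imposed by the split hold exactly.
4. We build an absorber, cover almost all other edges by a nibble, and absorb the remainder.

Several ideas come from earlier work. Farkas' lemma is used in this way in [13, 11, 1, 16]. Shifting dual weights by vertex potentials appears in [1, 16], and [16] chooses the potentials through a minimum-weight perfect matching. The plan of a fractional theorem, stability and absorption is that of [11]. Our last step follows the reserve-and-absorber scheme of [10]. Its bounded absorbers descend from [2, 3], and its flexible matchings from [18]. The convex program and Lemma 4.1 take the place of the discharging in [11, 1].

## 4. Fractional Decompositions

Everything rests on one inequality. Put
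$$\psi(a,b,c)=\frac{3(a^2+b^2)}{4(a^3+b^3+c^3)}.$$

**Lemma 4.1.** *If $a,a',b,c\ge0$ and $(b,c)\ne(0,0)$, then*
$$b\,\psi(a,b,c)+c\,\psi(a',c,b)\le1 .$$
*For every $\eta>0$ there is a $\kappa>0$ such that the left side is at most $1-\kappa$, unless $a,a',b,c$ are all within a factor $e^\eta$ of one another.*

*Proof.* The function $g(r)=2r^3/(3r^2+1)$ is increasing on $[0,\infty)$, and $g(2)>1$. Let $K=b^3+c^3$, and choose $r,r'\in[0,2)$ with $g(r)=b^3/K$ and $g(r')=c^3/K$. For $|x|\le1$,
$$g(1+x)+g(1-x)=1+\frac{3x^4}{16-12x^2+9x^4}\ge1 .$$
Since $g(r)+g(r')=1$, it follows that $r+r'\le2$, with equality only if $r=r'=1$.

If $b>0$, the AM–GM inequality gives $3a^2b\le2ra^3+b^3/r^2$, with equality only if $ra=b$. Hence
$$3b(a^2+b^2)\le 2ra^3+b^3\,\frac{3r^2+1}{r^2}=2r(a^3+K).$$
So $b\,\psi(a,b,c)\le r/2$, and this is trivial if $b=0$. Likewise $c\,\psi(a',c,b)\le r'/2$. This proves the inequality, and shows that equality forces $a=a'=b=c$.

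The last assertion follows by compactness. Normalize $\max\{b,c\}=1$ and let $a,a'$ range over $[0,\infty]$, where the corresponding term vanishes at $\infty$. ∎

Next we put a dual solution in normal form. For a weighting $z$ and a subgraph $H$, write $z(H)=\sum_{e\in H}z(e)$.

**Lemma 4.2.** *Suppose that a divisible graph $G$ has no fractional decomposition using $\mathcal T$. Then there are a circulation $M\ge0$ on $G$, with total flow $\lambda_v$ through each vertex $v$, and a weighting $z\ge0$, such that*

- *$z(e)=0$ whenever $M(e)>0$;*
- *$z(T)\ge\sum_{v\in T}\lambda_v^3$ for every $T\in\mathcal T$;*
- *$z(G)<\sum_v d(v)\lambda_v^3$.*

*Proof.* By Farkas' lemma there is a weighting $y$ with $y(T)\ge0$ for all $T\in\mathcal T$ and $y(G)<0$. Among nonnegative circulations, let $M$ minimize
$$\sum_e y(e)M(e)+\frac14\sum_v\lambda_v^4,$$
where $\lambda_v$ is half the total weight of the edges at $v$. The function is coercive, so a minimum exists. The constraints are linear, so there are Lagrange multipliers $p_v$ for which
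$$z(ab)=y(ab)+\tfrac12(\lambda_a^3+\lambda_b^3)+p_a-p_b$$
is nonnegative on every edge $a\to b$ and zero on the support of $M$. The multipliers cancel when we sum over a triangle or over $G$. This gives the other two properties. ∎

*Proof of Theorem 1.2.* Suppose not, and apply Lemma 4.2. A **triple** $(ab,c)$ consists of a **base** $a\to b$ with $M(ab)>0$ and a vertex $c$ with $abc\in\mathcal T$. Give it the mass
$$\mu(ab,c)=\tfrac34M(ab)(\lambda_a^2+\lambda_b^2)=M(ab)\,\psi(\lambda_a,\lambda_b,\lambda_c)\,(\lambda_a^3+\lambda_b^3+\lambda_c^3),$$
and let $\|\mu\|$ be the total mass. Since $z$ vanishes on bases,
$$\|\mu\|\le\sum_{(ab,c)}M(ab)\,\psi(\lambda_a,\lambda_b,\lambda_c)\,\big(z(bc)+z(ca)\big)\le z(G).\tag{1}$$
To see the second inequality, fix an edge $b\to c$. It occurs in triples with a base $a\to b$, and in triples with a base $c\to a'$. These bases have total $M$-weight at most $\lambda_b$ and $\lambda_c$, respectively. By Lemma 4.1, the coefficient of $z(bc)$ is therefore at most $1$.

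On the other hand, the hypothesis gives
$$\|\mu\|\ge\sum_{ab}M(ab)\,\frac{d(a)\lambda_a^2+d(b)\lambda_b^2}{2}=\sum_v d(v)\lambda_v^3>z(G),\tag{2}$$
a contradiction.

For the last assertion, an edge $uv$ lies in at least $d(u)+d(v)-n$ triangles. This is at least $\frac23\max\{d(u),d(v)\}$ when both degrees are at least $3n/4$. ∎

*Proof of Corollary 1.3.* Suppose that $d(v)\ge cn$ forces a fractional decomposition in all large divisible graphs with parts of size $n$. By [3, Corollary 1.6], for each fixed $c'>c$ and large $n$, the bound $d(v)\ge c'n$ forces a triangle decomposition. Theorem 1.2 lets us take $c=\frac34$. ∎

## 5. Tight Cuts

From now on, suppose that Theorem 1.1 is false. Fix a sequence of noncompletable $\frac14$-dense squares $P$ with $n\to\infty$. Asymptotic notation refers to this sequence, and we pass to subsequences freely. "Almost all" means all but an $o(1)$ fraction. A graph is **sparse** if its maximum degree is $o(n)$.

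When we claim that some constant works for every object of a given kind, it suffices to show that every sequence of such objects has a subsequence along which some constant works. We use this without further comment.

A **cut** is a partition of the vertices into two **sides** $V_1,V_2$. An edge or triangle is **monochromatic** if it lies in one side. A cut is **tight** if each side has $n/2+o(n)$ vertices in each part, and $n^2/4-o(n^2)$ entries of $P$ are monochromatic.

### 5.1 Stability

**Lemma 5.1.** *Let $G$ be obtained from $G_P$ by deleting a sparse divisible subgraph. Let $\mathcal T$ contain all but $o(n)$ of the triangles on each edge of $G$. If $G$ has no fractional decomposition using $\mathcal T$, then some subsequence has tight cuts.*

*Proof.* Take $M,\lambda,z,\mu$ as in Section 4.

**Step 1: $\lambda$ is almost constant.** Every edge $ab$ lies in at least $(\frac23-o(1))\max\{d(a),d(b)\}\ge n/2-o(n)$ members of $\mathcal T$. As in (2), we get $\|\mu\|\ge(1-o(1))z(G)$. Also $\|\mu\|=\Theta(n\sum_v\lambda_v^3)$.

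Fix $\eta>0$, and call a triple *level* if its three values of $\lambda$ are within a factor $e^\eta$ of one another. By the last part of Lemma 4.1, inequality (1) survives when all other triples have their masses multiplied by $1+\kappa$. So almost all the mass is on level triples. This remains true if $\eta\to0$ slowly.

The mass $\mu(ab,c)$ does not depend on $c$. Hence almost all the mass is on level triples for which at least $0.4n$ vertices have $\lambda$-value within a factor $e^\eta$ of $\lambda_a$. There are only $3n$ vertices, so these values $\lambda_a$ fall into at most seven ranges of ratio $1+o(1)$. Merge ranges whose ratio tends to $1$, and rescale $M$ by a constant and $z$ by its cube. We obtain a set $S$, on which $\lambda=1+o(1)$, with two properties:

- the triples inside $S$ carry at least an eighth of the mass;
- the triples meeting both $S$ and its complement carry an $o(1)$ fraction of it.

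The first property gives $\|\mu\|=O(n^2)$. The second then shows that edges with exactly one end in $S$ have total $M$-weight $o(n)$. Thus, for some constant $s$, the set $S$ has $sn+o(n)$ vertices in each part, and $M$ has weight $sn+o(n)$ inside $S$ between each two parts. A typical base in $S$ has almost all of its triples in $S$, so $s\ge\frac12$.

Suppose that $s<1$. For almost every $c\in C\setminus S$, all but $o(n)$ of the $M$-weight from $S\cap A$ to $S\cap B$ lies on edges with an end nonadjacent to $c$. So $c$ has at least $sn-o(n)$ non-neighbors in $S$, out of at most $n/2+o(n)$ in all. Hence $s=\frac12$, and $c$ lies in $n/4-o(n)$ entries whose other two vertices are in $S$. The same holds in $A$ and $B$, giving $3n^2/8-o(n^2)$ distinct entries. But $P$ has at most $n^2/4$ entries.

So $s=1$. There is then no other range, and $\sum_{v\notin S}\lambda_v^3=o(n)$.

**Step 2: the equality conditions.** Between each two parts, $M$ yields a fractional matching of size $n-o(n)$, so its support contains a matching of that size. Hence there is a permutation $\pi$, mapping $A\to B\to C\to A$, such that $v\to\pi v$ is an edge with $z=0$ for almost every $v$.

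Call each of the $3n^2$ pairs in $A\times B$, $B\times C$ or $C\times A$ an *arc*. Put $\bar z=\min\{z,3\}$ on edges and $\bar z=3$ on non-edges. For almost all arcs $(w,v)$,
$$\bar z(\pi v,w)+\bar z(w,v)\ge3-o(1).$$
Summing gives $\sum\bar z\ge\frac92n^2-o(n^2)$. If there are $m$ non-edges, then $m\le\frac34n^2+o(n^2)$, and Lemma 4.2 gives
$$\sum\bar z\le e(G)+3m+o(n^2)=3n^2+2m+o(n^2).$$
So all these estimates are asymptotically equalities. In particular, $P$ has $n^2/4-o(n^2)$ entries, and almost every vertex has $n/4+o(n)$ non-neighbors in each other part.

Put $h=1-\frac23\bar z\in[-1,1]$, and write $\approx$ when two functions differ by $o(1)$ on average. Then $h$ has mean $o(1)$, equals $-1$ on non-edges, and has sum at most $1+o(1)$ around almost every triangle of $K_{n,n,n}$. Moreover,
$$h(\pi v,w)\approx-h(w,v),\qquad\text{and so}\qquad h(\pi u,\pi v)\approx h(u,v).\tag{3}$$

**Step 3: the cut.** Let $(w,v)$ range over the non-edges, and $x$ over the part containing $v$. By (3), $h(\pi v,w)\approx1$. So $h(w,x)+h(x,\pi v)\le o(1)$ almost always. This sum has mean $o(1)$, because the non-edges form an almost regular graph. Therefore
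$$h(w,x)\approx-h(x,\pi v)\approx h(\pi^2v,x).$$

Define the distance between two vertices $u,u'$ of a part to be the mean of $|h(u,x)-h(u',x)|$ over $x$. We have shown that $w$ and $\pi^2v$ are at distance $o(1)$ for almost all non-edges $(w,v)$. So almost every vertex has $n/4-o(n)$ vertices within distance $o(1)$. Along a subsequence, each part therefore splits, up to $o(n)$ vertices, into at most four *clusters* of size at least $n/4-o(n)$, with diameter $o(1)$ and mutual distances $\Omega(1)$.

By (3), $\pi$ permutes the clusters, up to $o(n)$ vertices. By (3) again, $h$ is approximately constant on the arcs between any two clusters. Almost all non-edges entering a cluster $X$ come from $\pi^2X$. Following the three non-edges of a typical entry gives $\pi^6X=X$.

Suppose that $\pi^3X=X$. The non-edges from $\pi^2X$ to $X$ show that $h\approx-1$ on $\pi^2X\times X$, and that $h\approx1$ on $\pi X\times\pi^2X$. Applying $\pi$ to the latter gives $h\approx1$ on $\pi^2X\times X$, a contradiction.

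So every orbit of clusters has length six. Put $X,\pi^2X,\pi^4X$ on one side and $\pi X,\pi^3X,\pi^5X$ on the other, for one $X$ in each orbit. This cut is tight. ∎

### 5.2 Three Cases

**Lemma 5.2.** *After passing to a subsequence, one of the following holds.*

- ***Case I.*** *No subsequence has tight cuts.*
- ***Case II.*** *There is a tight cut for which $G_P[V_1]$ has $\Omega(n^3)$ triangles.*
- ***Case III.*** *The vertices split into four **classes**, each with $n/4+o(n)$ vertices in each part, and $n^2/4-o(n^2)$ entries lie inside classes.*

*Proof.* Suppose that both sides of a tight cut span $o(n^3)$ triangles, and work inside one side. Almost every vertex has $n/4+o(n)$ neighbors in each other part and lies in $o(n^2)$ triangles. Take such a vertex in $A$, with neighborhoods $B',C'$, and let $B'',C''$ be their complements in the side.

Almost all of $B'\times C'$ consists of non-edges. By the degrees, $B'\times C''$ and $B''\times C'$ are almost complete, and then $B''\times C''$ is almost empty. So almost every vertex of $A$ has neighborhoods within $o(n)$ of $(B',C')$ or of $(B'',C'')$. By the degrees again, each alternative occurs $n/4+o(n)$ times. The non-edges thus split each side into two classes. ∎

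Let $\mathcal C$ be empty in Case I, consist of the given cut in Case II, and consist of the three cuts that pair up the classes in Case III.

For $\sigma\in\mathcal C$, let $\chi_\sigma$ be $2$ on monochromatic edges and $-1$ on the others, and extend it linearly to chains. A triangle has $\chi_\sigma=6$ if it is monochromatic, and $\chi_\sigma=0$ otherwise. A chain is **null** if it is a circulation and every $\chi_\sigma$ vanishes on it. A triangle is **allowed** if it is null.

We will often make greedy choices. A **task** has a bounded set of **roots**. It chooses a bounded number of distinct **new** vertices, one at a time, each freely from $\Omega(n)$ candidates that may depend on the earlier choices. It then uses some edges among all these vertices, each with a new endpoint.

**Lemma 5.3.** *Let $1\le D=o(n)$ and let $F$ be sparse. Suppose that we have $O(Dn)$ tasks, and that each vertex is a root of $O(D)$ of them. They can be carried out edge-disjointly, avoiding $F$, so that each vertex takes part in $O(D)$ tasks.*

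*Proof.* Carry them out in turn. Never choose a vertex that has already been chosen $KD$ times, where $K$ is a large constant. This excludes $O(n/K)$ candidates. Also exclude any vertex joined to an earlier vertex of the current task by a used edge or an edge of $F$. This excludes $o(n)$ more. ∎

### 5.3 Balancing the Cuts

**Lemma 5.4.** *In Cases II and III, we may reassign $o(n)$ vertices, remove edge-disjoint triangles from $G_P$, and discard $o(n)$ isolated vertices, so that the remaining graph $G$ is null and has the following property.*

- *In Case II, every vertex has $o(n)$ non-neighbors on the other side, and $n/4+o(n)$ neighbors on its own side in each other part.*
- *In Case III, no edge lies inside a class, and every vertex has $o(n)$ non-neighbors outside its class.*

*Proof.* **Exceptional vertices.** Let $f(v)=d(v)-3n/4$. Let $\nu_\sigma(v)$ count the entries at $v$ that are not monochromatic for $\sigma$, and put $\delta_\sigma(v)=f(v)+\nu_\sigma(v)$. Thus $v$ lies in $n/4-\delta_\sigma(v)$ monochromatic entries.

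Let $\eta\to0$ so slowly that $\eta^2n\ge1$, that $\sum_v\delta_\sigma(v)\le\eta^3n^2$ for each $\sigma$, and that the sizes of the sides and classes are correct to within $\eta^2n$. The set $W_0$ of vertices with some $\delta_\sigma(v)\ge\eta n$ has size $O(\eta^2n)$. For each $\sigma$ separately, put each vertex of $W_0$ on the side where it has fewer neighbors. All notation now refers to the modified cuts.

Call $v$ *rich* for $\sigma$ if $\delta_\sigma(v)\ge2\eta n$. Let $W\subseteq W_0$ consist of the rich vertices in Case II, and of the vertices rich for at least two cuts in Case III. Call all other vertices *ordinary*.

In Case III, an ordinary vertex has $n/4-O(\eta n)$ entries whose other two vertices lie in one class. It is on the side of that class for all three cuts, and we regard it as a member of that class. In both cases, ordinary vertices have $\delta_\sigma=O(\eta n)$ for every $\sigma$.

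**Budgets.** The number $K_\sigma=\chi_\sigma(G_P)/6$ is an integer, since both $K_{n,n,n}$ and $P$ decompose into triangles. We must remove exactly $K_\sigma$ triangles that are monochromatic for $\sigma$.

Let the first side meet the parts in $n/2+\alpha_1$, $n/2+\alpha_2$ and $n/2+\alpha_3$ vertices, and put $\omega=\max\alpha_i-\min\alpha_i=O(\eta^2n)$. Let $E$ be $n^2/4$ minus the number of monochromatic entries. Direct calculation gives
$$K_\sigma=E+\alpha_1\alpha_2+\alpha_2\alpha_3+\alpha_3\alpha_1\ge E-\omega^2/3 .$$
Counting monochromatic entries through the smallest part of each side gives $E\ge n\omega/4$. Therefore
$$(1-O(\eta^2))E\le K_\sigma=o(n^2).$$

Now $E$ equals $\frac13\sum_vf(v)$ plus the number of entries that are not monochromatic. At most $|W|$ entries at a vertex of $W$ contain a second vertex of $W$. Hence
$$K_\sigma\ge\sum_{v\in W\text{ rich for }\sigma}b_\sigma(v),\qquad b_\sigma(v)=\nu_\sigma(v)+\tfrac13f(v)-O(\eta^2n)\ge\tfrac12\eta n.\tag{4}$$

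**Edges inside $W$.** Cover these greedily by triangles whose third vertex is ordinary. There is at most one cut for which neither end of a given edge is rich. If both ends lie on the same side of that cut, choose the third vertex on the other side, almost all of which is adjacent to both. Each monochromatic triangle can then be charged to a rich endpoint, and no vertex is charged more than $|W|$ times for any cut.

**Edges leaving $W$.** We treat the vertices $v\in W$ in turn, covering the edges at $v$ by a perfect matching between its two neighborhoods. Each ordinary vertex loses only $O(|W|)$ edges in this process.

Let $d\ge3n/4-o(n)$ be the size of each remaining neighborhood of $v$. Let $\kappa_\sigma$ be the number of its remaining neighbors on the opposite side of $\sigma$, minus $d$. A perfect matching with $m$ edges inside the side of $v$ has $m+\kappa_\sigma$ edges inside the opposite side, and creates $m$ monochromatic triangles. Our choice of sides and a count of the entries at $v$ give
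$$\max\{0,\ n/4-f(v)-2\nu_\sigma(v)\}-O(\eta^2n)\le\kappa_\sigma\le n/4+o(n).\tag{5}$$

**Case II.** Take a side containing at least half of the neighbors of $v$, say $x$ in one part and $y$ in the other. Then $x+y=d+|\kappa_\sigma|$, and both $x$ and $y$ are at least $|\kappa_\sigma|+n/4-o(n)$.

In the bipartite graph between these two sets, the minimum degrees of the two sets sum to at least $x+y-n/2-o(n)>|\kappa_\sigma|$. A vertex cover containing neither set has at least that size. By König's theorem there is a matching with $|\kappa_\sigma|$ edges.

The remaining neighbors form two balanced bipartite graphs across the cut. Their parts have size at least $n/4-o(n)$, and every vertex misses $o(n)$ edges, so they have perfect matchings. We have created $\max\{0,-\kappa_\sigma\}=O(\eta^2n)$ monochromatic triangles at $v$.

By (4), after treating all of $W$ we have not exceeded $K_\sigma$. Remove the $o(n^2)$ monochromatic triangles still required from $V_1$, greedily, avoiding vertices already used $\theta n$ times, where $\theta\to0$ slowly. This is possible because $V_1$ spans $\Omega(n^3)$ triangles. Case II is complete.

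**Case III.** Let $v\in W$ have $x_j$ and $y_j$ neighbors in class $j$ in the two other parts, and put $e_j=x_j+y_j$.

*Claim. Suppose that integers $m_\sigma\ge0$ are such that the numbers $u_\sigma=\kappa_\sigma+2m_\sigma$ are at least $n/7$ and sum to $d$. Then there is a perfect matching at $v$, with no edge inside a class, that creates $m_\sigma$ monochromatic triangles for each $\sigma$.*

For distinct classes $j,l$, let $\sigma$ be the cut that pairs them, and set
$$s_{jl}=\tfrac12(u_\sigma+e_j+e_l-d).$$
This equals $m_\sigma$ or $m_\sigma+\kappa_\sigma$, and is a nonnegative integer by (5). Also $\sum_{l\ne j}s_{jl}=e_j$. We need a matching with $s_{jl}$ edges between classes $j$ and $l$.

Both $x_j+x_l$ and $y_j+y_l$ lie between $n/4-o(n)$ and $n/2+o(n)$, while $u_\sigma\le d-2n/7$. Hence
$$s_{jl}\le\min\{x_j+x_l,\ y_j+y_l\}-n/56+o(n).\tag{6}$$

Hakimi's theorem [15] says that a multigraph with $\sum_jx_j$ edges has an orientation with out-degrees $x_j$ if every vertex set $J$ spans at most $\sum_{j\in J}x_j$ edges. For the multigraph $(s_{jl})$, this follows from (6) when $|J|=2$, and from $e_j\ge x_j$ when $|J|=3$. So there is a bijection between the two neighborhoods with the counts $s_{jl}$. Choose one that uses as few non-edges as possible.

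Suppose that it uses a non-edge $(b,c)$ of type $j\to l$, meaning that $b$ is in class $j$ and $c$ is in class $l$. If $x_j\ge n/1000$, exchange partners with another pair whose first vertex is in class $j$. For almost every such pair, both new pairs are edges and the counts are unchanged. The same works if $y_l\ge n/1000$.

Otherwise, let $k,k'$ be the other two classes, and call a type *common* if at least $n/1000$ pairs have it. By (6), we may assume that $l\to k$ is common, and that $k\to j$ or $k'\to j$ is common. If $k\to j$ is not common, then $k\to k'$ is, since $x_k\ge n/4-n/1000-o(n)$ and $y_l<n/1000$. So $j\to l$ lies on a directed cycle of length three or four whose other types are common.

Choose pairs $(b_t,c_t)$ around this cycle, starting with $(b,c)$, and replace them by the pairs $(b_{t+1},c_{t-1})$. This reverses the cycle and preserves every $s_{jl}$. For almost all choices, all the new pairs are edges. In each situation we have contradicted minimality, and the claim is proved.

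It remains to choose the $m_\sigma$. Put
$$\ell_\sigma(v)=\max\Big\{0,\Big\lceil\frac{n/7-\kappa_\sigma}{2}\Big\rceil\Big\},\qquad s(v)=\frac12\Big(d-\sum_\sigma\kappa_\sigma\Big).$$
The claim applies whenever $m_\sigma\ge\ell_\sigma(v)$ and $\sum_\sigma m_\sigma=s(v)$.

Some class $j$ lies on the side of $v$ for all three cuts, or on the opposite side for all three. Thus $\sum_\sigma\kappa_\sigma=\pm(d-2e_j)$, and $s(v)$ is a nonnegative integer. If some $\ell_\sigma(v)$ is positive, then $\sum_\sigma(\kappa_\sigma+2\ell_\sigma(v))\le n/7+n/2+o(n)<d$. So in every case $\sum_\sigma\ell_\sigma(v)\le s(v)$.

By (5),
$$\ell_\sigma(v)\le\max\{0,\ \nu_\sigma(v)+\tfrac12f(v)-\tfrac{3}{56}n+o(n)\}.$$
This is zero if $v$ is not rich for $\sigma$. If $v$ is rich, it is at most $b_\sigma(v)-|W|$, because $f(v)/6\le n/24<3n/56$. Let $K'_\sigma$ be the budget left after covering the edges inside $W$. Then (4) gives $\sum_v\ell_\sigma(v)\le K'_\sigma$.

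On edges between ordinary vertices, $\frac16\sum_\sigma\chi_\sigma$ is the indicator of lying inside a class. So after any valid choice of matchings, the three remaining budgets sum to the number of edges inside classes. In particular, $\sum_vs(v)\le\sum_\sigma K'_\sigma$. We may therefore start from the $\ell_\sigma(v)$ and add one unit at a time, reaching $\sum_\sigma m_\sigma(v)=s(v)$ for every $v$ without exceeding any $K'_\sigma$. Use the corresponding matchings.

The remaining budgets are nonnegative integers whose sum is the number of edges inside classes. These edges form a sparse graph. Assign them to the cuts according to the budgets. By Lemma 5.3, cover each by a triangle whose third vertex lies in the class paired with its own by the assigned cut. Such a triangle is monochromatic for that cut only, so the remaining graph is null. ∎

## 6. Trades and Absorbers

Let $G=G_P$ in Case I, and let $G$ be the graph from Lemma 5.4 otherwise. It remains to decompose $G$. Every edge of $G$ lies in at least $n/2-o(n)$ allowed triangles, and in $n/2+o(n)$ of them in Cases II and III. The arguments of this section are unaffected if a sparse subgraph is deleted from $G$.

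The **fibers** are the parts in Case I, and the intersections of the parts with the sides or classes in Cases II and III. The **template** $\Pi$ is a graph on the fibers. Two fibers are adjacent if they lie in different parts and, in Cases II and III, in different sides or classes. Every edge of $G$ lies over an edge of $\Pi$, except for the monochromatic edges in Case II. We will use the following fact.

**(E)** Any three vertices in fibers adjacent to a fiber $\Phi$ have $\Omega(n)$ common neighbors in $\Phi$. In Case II, one of the three may instead lie on the side of $\Phi$, in a different part.

**Lemma 6.1.** *Every null chain on $\Pi$ is a combination of triangles of $\Pi$, with integer coefficients if the chain is integral.*

*Proof.* In Case I, $\Pi$ is a triangle. In Case II, it is a directed hexagon with $\chi_\sigma=-6$, so the only null chain is zero.

In Case III, $\Pi$ has $12$ vertices, $36$ edges and $24$ triangles, and every vertex link is a hexagon. So it is a connected closed surface of Euler characteristic $0$. On the hexagon alternating between two classes, one $\chi_\sigma$ equals $12$ and the other two equal $-6$. Thus two of the $\chi_\sigma$ are independent on first homology. The surface is therefore a torus, and these functionals detect its homology group $\mathbb Z^2$. ∎

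### 6.1 Patches

A trade exchanges two triangle decompositions of one graph. We need a version with a boundary.

Let $Z$ be a circulation of bounded size with coefficients in $\{0,\pm1\}$. A **patch** for $Z$ is a task, rooted at the vertices of $Z$, that produces two families $\mathcal A^+,\mathcal A^-$ of allowed triangles such that

- each family is edge-disjoint;
- $\sum_{T\in\mathcal A^+}T-\sum_{T\in\mathcal A^-}T=Z$;
- every edge used, other than those of $Z$, has a new endpoint.

Patches can be glued. Suppose that, after choosing some new vertices, we write $Z$ as a signed sum of allowed triangles and of cycles that have patches. Suppose also that each edge of $Z$ occurs in one piece, and that every other edge that occurs has a new endpoint and occurs in exactly two pieces, with opposite signs. Then $Z$ has a patch, obtained by patching each piece with its own new vertices.

**Lemma 6.2.** *Every $4$-cycle $xyx'y'$ in $G$ with $x,x'$ in the same fiber has a patch.*

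*Proof.* Let $\Gamma$ be the graph on the common neighbors of $x$ and $x'$ in which $ww'$ is an edge when $xww'$ is an allowed triangle. For such an edge, the cycle $xwx'w'$ is a difference of two allowed triangles. Gluing gives two rules.

- **(R1)** We may replace $y$ or $y'$ by a new $\Gamma$-neighbor. We are done if we can join $y$ to $y'$ in $\Gamma$ by a path with a nonempty interior of new vertices.
- **(R2)** We are done if there are $\Omega(n)$ vertices $x''$ for which both $xyx''y'$ and $x''yx'y'$ have patches.

**Case III.** Here $\Gamma$ is an almost complete blow-up of a hexagon, and (R1) applies.

**Case II.** First let $x,x'\in A\cap V_1$; the other parts are symmetric. Call them *close* if they have $\Omega(n)$ common neighbors in $V_1$, say in $B$. From any vertex of $\Gamma$ we can reach $C\cap V_2$ in at most two steps. Any two vertices there have $\Omega(n)$ common $\Gamma$-neighbors in $B\cap V_1$. So (R1) handles close pairs.

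If $x,x'$ are not close, use (R1) to assume that $y,y'\in V_2$. Then (R2) applies if $\Omega(n)$ vertices of $A\cap V_1$ are close to both $x$ and $x'$.

Otherwise, let $(B',C')$ be the neighborhoods of $x$ in $V_1$, and $(B'',C'')$ their complements in $V_1$. Almost every vertex of $A\cap V_1$ has neighborhoods within $o(n)$ of one of these pairs, and each alternative occurs $n/4+o(n)$ times. The entries through vertices of the first kind cover almost all of $B''\times C''$. Those through the second kind cover almost all of $B'\times C'$. So $G[V_1]$ has $o(n^3)$ triangles, a contradiction.

If instead $x,x'\in V_2$, use (R1) to move $y,y'$ into a single fiber of $V_1$. Then exchange the roles of the two pairs.

**Case I.** Let $x,x'\in A$. The graph $\Gamma$ has at least $n/2-o(n)$ vertices in each of $B$ and $C$, and each vertex misses at most $n/4+o(n)$ vertices of the other part. Call $(x,x')$ *split* if these two sets can be partitioned as $B_1\cup B_2$ and $C_1\cup C_2$, with all four pieces of size $n/4+o(n)$, so that $B_1\times C_2$ and $B_2\times C_1$ contain $o(n^2)$ edges.

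We first show that (R1) applies unless $(x,x')$ is split along a subsequence. We may assume that $y,y'\in B$ and that they have $o(n)$ common $\Gamma$-neighbors. Their $\Gamma$-neighborhoods then give a partition $C_1\cup C_2$, up to $o(n)$ vertices, with pieces of size $n/4+o(n)$. If $\Omega(n)$ vertices of $\Gamma$ have $\Omega(n)$ neighbors in both pieces, then (R1) applies. Otherwise almost every vertex of $\Gamma\cap B$ misses almost all of one piece, and the bound on non-neighbors shows that the pair is split.

Now let $(x,x')$ be split. The pairs $B_i\times C_i$ are almost complete. By (R1) we may replace $y,y'$ by typical new vertices of $B_1$ and $B_2$; if both lead to the same $B_i$, we are already done.

Suppose that $\Omega(n)$ vertices $x''\in A$ have $\Omega(n)$ neighbors in both $B_1$ and $B_2$, and that their pairs with $x$ and with $x'$ are bounded away from being split. Choose such an $x''$ first, and then choose the replacements for $y,y'$ among its neighbors. We finish as in (R2).

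So we may assume that almost every $x''$ either misses almost all of $B_1$ or $B_2$, or forms a split pair with $x$ or $x'$. Two almost complete $\frac n4\times\frac n4$ blocks of non-edges between $B$ and $C$ either almost coincide or are almost vertex-disjoint. Hence, if $(x,x'')$ is split and $x''$ has $\Omega(n)$ neighbors in both $B_1$ and $B_2$, the common neighborhood of $x$ and $x''$ in $B$ is within $o(n)$ of $B_1\cup B_2$. Then $x''$ misses almost all of the set $B_3$ of the remaining neighbors of $x$ in $B$. Define $B_4$ in the same way from $x'$.

The sets $B_1,\dots,B_4$ are disjoint and have size $n/4+o(n)$, and almost every vertex of $A$ misses almost all of one of them. By the bound on non-neighbors, the corresponding sets $A_1,\dots,A_4\subseteq A$ also have size $n/4+o(n)$. In particular, $P$ has $n^2/4-o(n^2)$ entries.

Almost every entry meeting $B_1$ has its vertex of $A$ in $A_1$ and its vertex of $C$ in $C_2$. So $A_1\cup B_1\cup C_2$ contains $n^2/16-o(n^2)$ entries, and so does $A_2\cup B_2\cup C_1$. Their union is one side of a tight cut, which is impossible in Case I. ∎

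We next pass from $4$-cycles to all null chains.

**Lemma 6.3.** *Let $Z$ be a null chain on $G$.*

1. *If $Z$ is integral and of bounded size, a task rooted at its vertices expresses it as a bounded signed sum of allowed triangles, possibly overlapping.*
2. *If $|Z(e)|\le\eta$ for all $e$, then $Z=\sum_T c_TT$ over the allowed triangles, with $|c_T|=O(\eta/n)$.*

*Proof.* In Case II, first clear each monochromatic edge by subtracting a multiple of an allowed triangle on it. In (2), average over all allowed triangles on the edge. This uses coefficients $O(\eta/n)$ and leaves $|Z(e)|=O(\eta)$. So we may assume that $Z$ lies over $\Pi$.

Choose a copy of $\Pi$ in $G$, vertex by vertex. Write $v^*$ for its vertex in the fiber of $v$, and $e^*$ for its edge corresponding to $e$. For each vertex $v$ of $Z$, choose a common neighbor $m_v$ of $v$ and $v^*$ in an adjacent fiber.

For an edge $e=ab$, let $Z_e$ be the closed walk $a,b,m_b,b^*,a^*,m_a$. By (E), choose $a'$ in the fiber of $a$ adjacent to $b$, $b^*$ and $m_a$. Then $Z_e$ is the sum of the closed walks
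$$(a,b,a',m_a),\qquad(b,m_b,b^*,a'),\qquad(a',b^*,a^*,m_a).$$
Each of these is zero or has a patch by Lemma 6.2. Since $Z$ is a circulation,
$$Z=\sum_eZ(e)Z_e+\sum_eZ(e)e^* .$$
The last sum is a null chain on the copy of $\Pi$, so Lemma 6.1 proves (1).

For (2), make every choice uniformly at random and take expectations. Fix a triangle $T$. For $j=0,1,2$, there are $O(n^{2-j})$ edges $e$ sharing $j$ vertices with $T$. For each of them, $T$ occurs in the expression for $Z_e$ with probability $O(n^{j-3})$, because its other vertices must be chosen at random. The last sum needs coefficients $O(\eta n^2)$, and $T$ lies in the copy of $\Pi$ with probability $O(n^{-3})$. The total is $O(\eta/n)$. ∎

**Lemma 6.4.** *Every null subgraph $L\subseteq G$ of bounded size has a patch.*

*Proof.* By Lemma 6.3, write $L=\sum_i\varepsilon_iT_i$ with $\varepsilon_i=\pm1$. We remove the overlaps by replacing each occurrence of an edge with its own path.

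Let $T_i=abc$, where in Case II the vertex $a$ is alone on its side. By (E), choose new vertices $c',a',b'$ in that order, in the fibers of $c,a,b$. Take $c'$ adjacent to $a,b$, then $a'$ adjacent to $b,c,c'$, and then $b'$ adjacent to $c,a,a'$.

The three directed paths $bc'a$, $ca'b$ and $ab'c$, one for each edge of $T_i$, form a hexagon $H_i$. It is the sum of the triangles $a'bc'$ and $a'b'c$ and the $4$-cycle on $a,b',a',c'$. So $H_i$ has a patch.

For each edge $ab$, pair off its occurrences in the $T_i$ with opposite signs. One positive occurrence is left over exactly when $ab\in L$, and then $ab$ and the corresponding path form an allowed triangle.

Two paired occurrences give a $4$-cycle $ac'bc''$. If $c'$ and $c''$ lie in the same fiber, Lemma 6.2 gives a patch. Otherwise, use (E) to choose a new vertex $a_1$ in the fiber of $a$, adjacent to $b,c',c''$. The $4$-cycle then splits into $ac'a_1c''$ and two allowed triangles, so it again has a patch.

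Finally, $L$ is the sum of these leftover triangles and $4$-cycles, minus $\sum_i\varepsilon_iH_i$. Glue the patches. ∎

### 6.2 The Absorber

We need two routing tools. The first is the Beneš network [5]. For $m\ge2$ a power of two, it is an acyclic digraph with $m$ inputs, $m$ outputs, $O(m\log m)$ nodes and bounded degrees, in which any $k$ inputs can be joined to any $k$ outputs by disjoint paths. The second is a matrix version of the same idea.

**Lemma 6.5.** *Let $Y$ be a matrix with entries in $\{0,\pm1\}$, all line sums zero, and columns indexed by the vertices of a hypercube. Its rows can be written as*
$$Y(u,\cdot)=\sum_{qq'}c(u,qq')\,(\mathbf 1_q-\mathbf 1_{q'}),$$
*summed over the edges of the hypercube, with integers $|c(u,qq')|\le2$ such that $\sum_uc(u,qq')=0$ for each $qq'$.*

*Proof.* Use induction on the dimension. In dimension zero, $Y=0$.

Otherwise, add the columns in pairs along one direction of the cube, obtaining a matrix $S$. By integrality of flows, we can round the entries of $S/2$ to get an integer matrix $S_0$ with zero line sums. Both $S_0$ and $S_1=S-S_0$ have entries in $\{0,\pm1\}$ and zero line sums. The difference between $Y$ and the matrix with halves $S_0,S_1$ has the required form, using only edges in the chosen direction. Apply induction to each half. ∎

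**Lemma 6.6.** *Fix $0<\gamma<1$, and let $X\subseteq G$ have maximum degree $O(n^{1-\gamma})$. There is a sparse graph $J\subseteq G-X$ such that $L\cup J$ decomposes into allowed triangles for every null subgraph $L\subseteq X$.*

*Proof.* **Tokens.** Write $[Z]=(\partial Z,(\chi_\sigma(Z))_\sigma)$, so that $Z$ is null exactly when $[Z]=0$. Fix a walk in $\Pi$ from one base fiber to each fiber. Let $\rho(v)$ be the vector of $\chi$-values of the walk that ends at the fiber of $v$, and put
$$[u,v]=\big(v-u,\ \rho(v)-\rho(u)\big).$$
Let $g_1,\dots,g_k$, where $k\le2$, be a basis of the lattice of values $[Z]$ of closed walks in $\Pi$. For every edge $e=a\to b$ of $G$, the value $[e]+[b,a]$ is a bounded integer combination of the $g_j$.

A *type* is an ordered pair $(u,v)$ of distinct vertices, with value $[u,v]$, or one of the symbols $\pm g_j$. The opposite of $(u,v)$ is $(v,u)$. A *token* of a type is a bounded subgraph $Z\subseteq G$ whose $[Z]$ is the value of that type.

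Finding a token is a task, rooted at $u,v$ or at no vertex. Indeed, lift a suitable walk of length at least two in $\Pi$ by (E). Then replace each edge traversed backwards by the other two edges of an allowed triangle on it, using a new vertex.

**Relations.** Choose a vertex set $U$ of size $\Theta(n^{1-\gamma/2})$, and a map $r:V(G)\to U$ whose preimages have size $O(n^{\gamma/2})$. Choose a disjoint vertex set $Q$, of size a sufficiently large power of two of order $n^{1-\gamma/2}$, and regard it as a hypercube. Greedily assign a vertex $q_e\in Q$ to each $e\in X$, so that edges whose images under $r$ meet receive different vertices.

A *relation* is a bounded list of types, possibly together with an edge of $X$, whose values sum to zero. We use the following ones.

- For each $e=a\to b$ in $X$, take $e$ and the types $(b,r(b))$, $(r(b),q_e)$, $(q_e,r(a))$, $(r(a),a)$, together with the required symbols $\pm g_j$. Omit any pair with equal entries.
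- For each $u\in U$ and each edge $qq'$ of the hypercube, take two copies of the list $(u,q),(q,q'),(q',u)$ and two copies of its opposite.

Let $L\subseteq X$ be null. We claim that we can select relations that contain exactly the edges of $L$, and contain each type as often as its opposite.

Select the relations of the edges of $L$. The terms $(v,r(v))$ cancel because $L$ is a circulation, and the symbols $\pm g_j$ cancel because $L$ is null. The net counts of the terms $(u,q)$ form a matrix as in Lemma 6.5. That lemma shows how to cancel them with relations of the second kind, proving the claim.

**Cells.** Give every occurrence of a type in a relation its own token, called a *terminal*. The terminals of a relation, together with its edge if it has one, form a null graph. We call this graph a *cell*.

For each pair of opposite types $\pm\tau$ that occurs, add spare terminals until both have the same number $m\ge2$, a power of two chosen as small as possible. Take a Beneš network of order $m$. Give each node $x$ a token $x^+$ of type $\tau$ and a token $x^-$ of type $-\tau$. Declare the following unions to be cells as well:

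- $x^+\cup x^-$, for each node $x$;
- $x^+\cup x'^-$, for each arc $xx'$;
- the $i$th terminal of type $\tau$ together with $x^-$, where $x$ is the $i$th input;
- the $i$th terminal of type $-\tau$ together with $x^+$, where $x$ is the $i$th output.

If equally many terminals of the two types are left unused, join the corresponding inputs and outputs by disjoint paths. These paths partition the unused terminals and all the network tokens into cells. With the claim above, this shows that $L$ together with all the tokens can be partitioned into cells.

**Embedding.** Put $D=n^{1-\gamma/2}\log^2n$. There are $O(Dn)$ tokens, and each vertex is a root of $O(D)$ of them. By Lemma 5.3, they can be chosen edge-disjointly in $G-X$.

Each token lies in $O(1)$ cells, so each vertex lies in $O(D)$ cells. By Lemmas 6.4 and 5.3, we can choose patches for all cells whose additional edges are disjoint from one another, from the tokens and from $X$.

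Let $J$ consist of the tokens and these additional edges. Given $L$, use $\mathcal A^+$ for each cell of the partition above, and $\mathcal A^-$ for every other cell. ∎

## 7. The Proof

The nibble needs a fractional decomposition with small weights.

**Lemma 7.1.** *Let $G'$ be obtained from $G$ by deleting a sparse null subgraph. Then $G'$ has a fractional decomposition into allowed triangles with all weights at most $3\log n/n$.*

*Proof.* In Cases II and III, give every allowed triangle the weight $2/n$. The difference between $G'$ and the resulting chain is null, and is $o(1)$ on every edge. By Lemma 6.3(2), we can correct it by changing each weight by $o(1/n)$.

In Case I we average many decompositions, as in [17]. Put $k=\lfloor n/\log n\rfloor$, and choose $k$ fractional decompositions in turn. Each avoids the triangles whose accumulated weight has reached $1$. An edge lies in at most $k$ such triangles, so Lemma 5.1 always supplies the next decomposition. No triangle accumulates weight more than $2$, and the average has weights at most $2/k$. ∎

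We use the following special case of a theorem of Ehard, Glock and Joos [12, Theorem 1.2].

**Theorem 7.2.** *Let $\theta=1/900$ and let $\Delta$ be large. Let $\mathcal H$ be a $3$-uniform hypergraph with maximum degree at most $\Delta$, maximum codegree at most $\Delta^{1/2}$, and at most $\exp(\Delta^{\theta^2})$ edges. Given at most $\exp(\Delta^{\theta^2})$ sets of edges, each of size at least $\Delta^{3/2}$, there is a matching containing $(1\pm\Delta^{-\theta})|E|/\Delta$ edges of each given set $E$.*

*Proof of Theorem 1.1.* Put $\gamma=10^{-4}$ and $p=n^{-\gamma}$. Form $X_0$ by including each edge of $G$ independently with probability $p$. By Chernoff's inequality, we may assume that $X_0$ has maximum degree $O(pn)$, and that every edge of $G$ lies in at least $p^2n/3$ allowed triangles whose other two edges are in $X_0$.

By Lemma 5.3, extend $X_0$ to a union $X$ of edge-disjoint allowed triangles, with maximum degree $O(pn)$. Take $J$ from Lemma 6.6. The case $L=\varnothing$ shows that $J$ is null. So Lemma 7.1 gives a fractional decomposition $\phi$ of $G'=G-X-J$.

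Put $D=n/(3\log n)$, and retain each allowed triangle $T$ of $G'$ independently with probability $D\phi(T)$. We may assume that every edge of $G'$ lies in $D\pm D^{2/3}$ retained triangles. Regard these triangles as a hypergraph on the edges of $G'$, which has maximum codegree one.

Apply Theorem 7.2 with $\Delta=D+D^{2/3}$, taking for each vertex of $G'$ the set of retained triangles that contain it. We obtain edge-disjoint allowed triangles that cover all of $G'$ except for a graph $R$ of maximum degree at most $n^{0.999}$.

Cover the edges of $R$ greedily by allowed triangles whose other two edges lie in $X_0$. Never choose a third vertex that has already been chosen $p^2n/100$ times. This excludes $O(n^{0.999}/p^2)=o(p^2n)$ vertices. Edges already used exclude at most $p^2n/25+o(p^2n)$ further choices. So a choice is always available.

What remains of $G$ is $L\cup J$ for some $L\subseteq X$. Since $G$, $J$ and all the removed triangles are null, so is $L$. By Lemma 6.6, $L\cup J$ decomposes into triangles.

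Hence $G$ has a triangle decomposition, and so does $G_P$. This contradicts the choice of $P$. ∎

## 8. Future Directions

The main open question is Conjecture 3.1 for small orders. Theorem 1.2 shows that no order admits a fractional obstruction, but our absorption argument needs $n$ to be very large.

It is also natural to ask whether Corollary 1.3 holds with $\epsilon=\frac14$. Lemmas 5.1 and 6.2 use the fact that the non-edges decompose into triangles, and without this there are other extremal graphs. For example, blow up each element of $\mathbb Z_9$ to $n/3$ vertices. Join class $i$ completely to classes $i+1$ and $i+4$, and by an $n/12$-regular graph to class $i+7$. Give these three kinds of edges the weights $-2,1,4$. Every triangle then has nonnegative weight, and the total weight is zero.

Finally, Theorem 1.2 applies to an arbitrary graph $H$ through the tripartite product $H\times K_3$. A family of triangles fractionally decomposes $H$ whenever every edge $uv$ lies in at least $\frac23\max\{\deg u,\deg v\}$ of its members. This gives a short proof of the fractional theorem of [11]. For complete graphs, it lowers the codegree bound of [9] from $0.73n$ to $2n/3$. We would like to know whether Lemma 4.1 has a useful analogue for larger cliques.
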